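\documentclass[oneside,10pt,leqno]{amsart}
\usepackage{amssymb,amsmath}
\def\gh{\mathfrak{h}}
\def\gm{\mathfrak{m}}
\def\gg{\mathfrak{g}}
\def\so{\mathfrak{so}}
\def\su{\mathfrak{su}}
\def\gu{\mathfrak{u}}
\def\gsl{\mathfrak{sl}}
\def\ggl{\mathfrak{gl}}
\def\gsp{\mathfrak{sp}}
\def\spin{\mathfrak{spin}}
\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\H{\mathbb{H}}
\def\R{\mathbb{R}}
\def\cF{\mathcal{F}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\Ad{{\rm Ad}}
\def\Ric{{\rm Ric}}
\def\diag{{\rm diag}}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title{Completely Reducible Conformal Holonomy in Arbitrary Signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

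\begin{abstract}
We classify the irreducible, and more generally the completely reducible,
holonomy algebras of smooth conformal manifolds in every dimension $n\geq 3$
and every signature. We first show that every conformal holonomy algebra
satisfies a Ricci--flat form of Berger's criterion. Passage to a compact real
form then reduces the classification to five real form families, and we realize
every algebra that results. In particular this settles which isotropy
representations of symmetric spaces are conformal holonomy representations.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Berger's list of irreducible holonomy algebras \cite{B1955} organizes much of
riemannian and pseudo--riemannian geometry. Its conformal counterpart concerns
the normal tractor connection of a connected conformal manifold of signature
$(p,q)$, $n=p+q\geq 3$. This is a metric connection on a vector bundle whose
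fiber $V$ has signature $(p+1,q+1)$. Its holonomy algebra $\gh\subset\so(V)$ is
the \emph{conformal holonomy algebra}. It detects Einstein metrics in the
conformal class, twistor spinors, and constructions of Fefferman type. Here we
determine all irreducible conformal holonomy algebras, and in fact all those
that act completely reducibly on $V$. The manifolds are $C^\infty$ and need not
be compact.

The riemannian case is due to Armstrong \cite{A2007}; see also \cite{AL2012}.
The irreducible lorentzian case is due to Di Scala and Leistner \cite{DL2011}
and to Alt, Di Scala and Leistner \cite{ADL2014}. In higher signature the known
results require extra hypotheses. Alt \cite{Alt2012} listed the candidates that
are transitive on the M\"obius sphere, among them $Spin(1,8)$. The paper
\cite{ADL2014} asks whether the isotropy representation of an irreducible
symmetric space can be a conformal holonomy representation, and answers this for
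analytic structures of odd dimension. In that setting the Fefferman--Graham
ambient metric is a true Ricci--flat metric with the same holonomy algebra
\cite{GW2012, CGGH2016}, so Berger's list applies. In even dimension the ambient
metric is obstructed; see \cite{LL2017} for the relation of the obstruction to
holonomy.

We follow the method used by Chen and Wolf \cite{CW2018} for weakly symmetric
spaces. One groups together all real objects with a given complexification,
solves the problem for the compact member, and recovers the other members and
their signatures from involutions. We apply this both to holonomy
representations and to the Einstein manifolds that realize them.

\begin{definition}
{\rm Let $\gh_u\subset\so(V_u)$ with $V_u$ euclidean. Its {\bf real form family}
consists of the real orthogonal representations with the same complexification
({\bf real members}), and of that complexification regarded as a real
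representation, with the real part of its bilinear form (the {\bf complex
member}).}
\end{definition}

Let $\cK_0(\gh)$ be the space of algebraic curvature tensors on $V$ that have
values in $\gh$ and have zero Ricci tensor.

\begin{theorem}\label{criterion}
Let $\gh\subset\so(V)$ be a conformal holonomy algebra, $n\geq 3$, and let $\cO$
be any dense open subset of the null cone of $V$. Then $\gh$ is spanned by the
values of those $R\in\cK_0(\gh)$ that satisfy $R(X,\cdot)=0$ for some $X\in\cO$.
\end{theorem}

The families that will occur are the following. Each algebra is followed by the
signature of its representation space, with $a+b=k$ and $r+s=m$.
{\small
\begin{equation}\label{table}
\begin{tabular}{|c|l|l|l|}\hline
 & $\gh_u$ on $V_u$ & real members & complex member\\ \hline\hline
(1) & $\so(k)$ on $\R^k$, $k\geq5$ & $\so(a,b)$: $(a,b)$ & $\so(k;\C)$: $(k,k)$\\ \hline
(2) & $\su(m)$ on $\C^m$, $m\geq3$ & $\su(r,s)$: $(2r,2s)$ & $\gsl(m;\C)$: $(2m,2m)$\\
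 & & $\gsl(m;\R)$: $(m,m)$ & \\ \hline
(3) & $\gsp(m)$ on $\H^m$, $m\geq2$ & $\gsp(r,s)$: $(4r,4s)$ & $\gsp(m;\C)$: $(4m,4m)$\\
 & & $\gsp(m;\R)$: $(2m,2m)$ & \\ \hline
(4) & $\gg_2$ on $\R^7$ & $\gg_2$: $(7,0)$, $(0,7)$ & $\gg_{2,\C}$: $(7,7)$\\
 & & $\gg_{2(2)}$: $(3,4)$, $(4,3)$ & \\ \hline
(5) & $\spin(7)$ on $\R^8$ & $\spin(7)$: $(8,0)$, $(0,8)$ & $\spin(7;\C)$: $(8,8)$\\
 & & $\spin(3,4)$: $(4,4)$ & \\ \hline
\end{tabular}
\end{equation}
}
Here $\gsl(m;\R)$, $\gsp(m;\R)$, $\gsl(m;\C)$ and $\gsp(m;\C)$ act on the sum of
the standard representation and its dual. All other entries are irreducible.

\begin{theorem}\label{main}
Let $V$ have signature $(p+1,q+1)$, $p+q\geq3$, and let $\gh\subset\so(V)$ act
completely reducibly. Then $\gh$ is the holonomy algebra of a conformal manifold
of signature $(p,q)$ if and only if there are decompositions
$$
V=V_0\oplus V_1\oplus\dots\oplus V_\ell \ \text{ (orthogonal)},\qquad
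\gh=\gh_1\oplus\dots\oplus\gh_\ell,\qquad \ell\geq0,
$$
such that $\gh_i$ acts only on $V_i$ and each $(\gh_i,V_i)$ is an entry of
{\rm(\ref{table})}.
\end{theorem}

\begin{corollary}\label{irred}
The irreducible conformal holonomy algebras are exactly
\begin{gather*}
\so(p+1,q+1),\quad \su(r,s)\ (rs>0,\ r+s\geq3),\quad \gsp(r,s)\ (rs>0),\\
\gg_{2(2)},\quad \spin(3,4),\quad \so(k;\C)\ (k\geq5),\quad \gg_{2,\C},\quad \spin(7;\C).
\end{gather*}
\end{corollary}

Section \ref{sec2} contains the proof of Theorem \ref{criterion}. Dimension $4$
needs its own argument. In Section \ref{sec3} we pass to compact real forms and
obtain the necessity in Theorem \ref{main}. In Section \ref{sec4} we use real
form families of homogeneous Einstein manifolds to realize the algebras with
several summands or with a complex summand. The remaining algebras are realized
in Section \ref{sec5}. Section \ref{sec6} answers the question of \cite{ADL2014}
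and writes out the cases of low index. We do not classify the algebras that fail
to be completely reducible, although Theorem \ref{criterion} applies to them.

Several ingredients are known. Lemma \ref{divergence} is a case of the theorem
of \v Cap, Gover, Graham and Hammerl \cite{CGGH2016}, and we include a short
proof. Cones and their products were used for conformal holonomy in
\cite{A2007, AL2012}. Examples with holonomy $\gg_{2(2)}$ and $\spin(3,4)$ are in
\cite{LN2012, GW2012, ALN2020}, and the quotient in Section \ref{sec5} is of the
kind introduced by Galicki \cite{Gal1991}. To our knowledge, Theorem
\ref{criterion} for arbitrary smooth structures and the exact lists in Theorem
\ref{main} and Corollary \ref{irred} are new.

\section{The Berger Criterion}\label{sec2}

By a \emph{cone} we mean a pseudo--riemannian manifold with a free action of
$\R^+$ by homotheties, whose generator $T$ satisfies $\nabla T={\rm id}$. Suppose
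that the signature is $(p+1,q+1)$, and let $\cN$ be a component of the
hypersurface $\langle T,T\rangle=0$. The tangent bundle of $\cN$ is $T^\perp$,
and $M=\cN/\R^+$ has a conformal structure of signature $(p,q)$. We use two
facts.
\begin{itemize}
\item[(a)] Every conformal manifold arises in this way from a cone with $\Ric=0$
along $\cN$. If $n\ne4$ one can also arrange $\nabla\Ric=0$ along $\cN$
\cite[Chapters 2 and 3]{FG2012}.
\item[(b)] If $\Ric=0$ along $\cN$, the restriction of the Levi--Civita
connection to $\cN$ is the pullback of the normal tractor connection of $M$
\cite{CG2003}.
\end{itemize}
So we identify $V$ with the tangent space of the cone at a base point of $\cN$.
The algebra $\gh$ extends to a parallel bundle of algebras over $\cN$, again
denoted $\gh$. It contains $R(u,v)$ for $u,v\in T^\perp$, where $R$ is the
curvature of the cone.

From $\nabla T={\rm id}$ we get $R(T,\cdot)=0$. Differentiating, and then using
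the second Bianchi identity, we obtain
\begin{equation}\label{euler}
(\nabla_uR)(T,v)=-R(u,v),\qquad \nabla_TR=-2R .
\end{equation}

\begin{lemma}\label{divergence}
Suppose that $n\ne4$, and that $\Ric$ and $\nabla\Ric$ vanish along $\cN$. Then
all values of $R$ at points of $\cN$ lie in $\gh$.
\end{lemma}

\begin{proof}
Along $\cN$ choose a local null field $Y$ with $\langle T,Y\rangle=1$, and an
orthonormal frame $e_1,\dots,e_n$ of $\{T,Y\}^\perp$ with
$\langle e_i,e_i\rangle=\epsilon_i$. Let $v$ be one of the $e_j$. It suffices to
show that $R(Y,v)\in\gh$. The contracted Bianchi identity gives
$$
{\sum}_i\epsilon_i(\nabla_{e_i}R)(e_i,v)+(\nabla_TR)(Y,v)+(\nabla_YR)(T,v)=0 .
$$
By (\ref{euler}) the last two terms add up to $-3R(Y,v)$. For fields $u,w$
tangent to $\cN$ we have $\nabla_uw\equiv-\langle u,w\rangle Y$ modulo $T^\perp$.
Also $\nabla_{e_i}(R(e_i,v))\in\gh$. Hence, modulo $\gh$,
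$$
(\nabla_{e_i}R)(e_i,v)\equiv\epsilon_iR(Y,v)+\langle e_i,v\rangle R(e_i,Y).
$$
The first sum is therefore congruent to $(n-1)R(Y,v)$, and $(n-4)R(Y,v)\in\gh$.
\end{proof}

Given a path in $\cN$ from the base point to a point $y$, transport $T_y$ and
$R_y$ back to $V$. We obtain a null vector $X$ and a Ricci--flat curvature tensor
$R$ with $R(X,\cdot)=0$. Let $\Omega$ be the restriction of $R$ to
$\Lambda^2X^\perp$. By the Ambrose--Singer theorem, the values of all these
$\Omega$ span $\gh$.

Now prolong the path along the radii of a coordinate ball about $y$. Then $X$ and
$R$ depend smoothly on the endpoint. Since $\nabla T={\rm id}$,
\begin{equation}\label{open}
\text{\it the endpoint determines $X$ by a local diffeomorphism into the null cone.}
\end{equation}
A linear subspace of $\gh$ is closed. So $\gh$ is already spanned by the values
of those $\Omega$ for which $X\in\cO$. With Lemma \ref{divergence} this proves
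Theorem \ref{criterion} for $n\ne4$.

We will often use that a nonempty open subset of the real null cone is Zariski
dense in the complex null cone, which is irreducible.

\begin{proof}[Proof of Theorem \ref{criterion} for $n=4$]
We complexify $V$ and $\gh$ without changing notation. This is harmless, because
the real and imaginary parts of a tensor that annihilates a real vector also
annihilate it. If $V$ is irreducible then $\gh=\so(6;\C)$, since no proper
subalgebra is irreducible, and $R$ itself lies in $\cK_0(\gh)$. So assume that
$V$ is reducible.

Identify $\Lambda^2V$ with $\so(V)$ by
$(u\wedge v)w=\langle u,w\rangle v-\langle v,w\rangle u$. Choose a null vector
$Y$ with $\langle X,Y\rangle=1$ and set $V'=\{X,Y\}^\perp$. For
$\beta\in\Lambda^2V'$ and $u\in V'$,
\begin{equation}\label{blocks}
R(\beta)=W\beta+X\wedge C\beta,\qquad R(Y\wedge u)=C^tu+X\wedge Bu .
\end{equation}
Here $W$ is a Ricci--flat curvature tensor on $V'$. The map
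$C:\Lambda^2V'\to V'$ satisfies the cyclic identity and has zero contraction. The
map $B$ is symmetric and trace--free.

If we replace $B$ by any other symmetric trace--free map, $R$ remains a
Ricci--flat curvature tensor that annihilates $X$, and $\Omega$ is unchanged. So
it suffices to choose $B$ with $R(Y\wedge u)\in\gh$ for all $u$. By (\ref{open})
we may assume that $X$ is generic, and that the ranks of $W$ and $\Omega$ are
constant near the endpoint of the path.

Suppose that $V$ has a proper nonzero nondegenerate invariant subspace. Then
$X=X_1+X_2$ with non--null components in that subspace and its complement. Every
$R(\beta)$ annihilates both components. Taking $Y$ in their span we get $C=0$,
and $B=0$ works.

Otherwise a minimal invariant subspace $E$ is totally isotropic. Take $Y\in E$
and put $F=E\cap X^\perp\subset V'$. Then $C\beta=R(\beta)Y\in F$. If
$\ker W\subset\ker C$, write $C=\Phi W$ with $\Phi:\Lambda^2V'\to F$ and put
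$B=\Phi W\Phi^t$. This map is symmetric with image in the isotropic space $F$, so
it is trace--free. Moreover $R(Y\wedge u)=R(\Phi^tu)\in\gh$, as required.

It remains to treat $\ker W\not\subset\ker C$. Then $\gh$ contains an element
$X\wedge f$ with $0\ne f\in F$, and this holds for an open set of real null
vectors $X$. In particular $\dim E$ is $2$ or $3$.

{\bf Case (1):} $\dim E=2$. Let $f_X\in E\cap X^\perp$ be the image of $X$ under
a fixed generator of $\Lambda^2E$. By Zariski density $X\wedge f_X\in\gh$ for all
complex null $X$. If $w\in E^\perp$ and $X+w$ is null, then $f_{X+w}=f_X$, so
$w\wedge f_X\in\gh$. For generic $X$ these $w$ span $E^\perp$. Hence
$E\wedge E^\perp\subset\gh$.

Now $C=c\otimes f$ with $c\in\Lambda^2V'$. The cyclic identity gives
$c=f\wedge\gamma$ with $\gamma\in V'$. The vanishing of the contraction gives
$\langle\gamma,f\rangle=0$, so $\gamma\in E^\perp$. Thus $C^tu\in\gh$, and $B=0$
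works.

{\bf Case (2):} $\dim E=3$. The image of $\gh$ in $\ggl(E)$ is irreducible and
contains a nilpotent element of rank one, so it contains $\gsl(E)$. The kernel of
$\gh\to\ggl(E)$ is a submodule of $\Lambda^2E$, so it is $\Lambda^2E$ or $0$.

Suppose that the kernel is $\Lambda^2E$. Then $\gh$ contains every element of
$\so(V)$ that preserves $E$ and has trace zero there. Let $f_1,f_2$ be a basis of
$F$, and let $f_1^*,f_2^*\in V'$ be a dual isotropic basis. Since $C$ has values
in $F$, the cyclic identity gives
$$
\langle C(f_1\wedge f_2),u\rangle=0,\qquad
{\sum}_j\langle C(f_j\wedge f_j^*),u\rangle
={\sum}_j\langle C(f_j\wedge u),f_j^*\rangle .
$$
The last sum is the contraction of $C$, so it vanishes. These identities say that
$C^tu$ preserves $F$ and has trace zero on it. As $C^tu$ annihilates $Y$, it lies
in $\gh$. Again $B=0$ works.

Suppose that the kernel is $0$. Then $\gh$ is $\gsl(E)$ or $\ggl(E)$, acting on
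$V=E\oplus E^*$. Write $X=X_++X_-$ accordingly. Every $R(\beta)$ annihilates
$X_+-X_-$, so all values of $W$ annihilate a common nonzero vector of
$V'\cong X^\perp/\C X$. The operator $W$ preserves each of the two ideals
$\gsl(2;\C)$ of $\so(V')$. An element of one of these ideals that annihilates a
nonzero vector is nilpotent. Hence $W\beta$ and $R(\beta)$ are nilpotent, and
$\gh=\gsl(E)$.

In this last situation we verify the theorem directly. The tensors
$(X_+\wedge X_-)\otimes(X_+\wedge X_-)$ lie in $\cK_0(\gsl(E))$ and annihilate
$X$. Their values, for $X\in\cO$, span $\gsl(E)$.
\end{proof}

\section{Real Form Families of Holonomy Algebras}\label{sec3}

\begin{lemma}\label{split}
Let $\gh$ be a conformal holonomy algebra, and let $V_\C=\bigoplus U_i$ be an
orthogonal decomposition into $\gh$--invariant subspaces. Put
$\gh_i=\gh_\C\cap\so(U_i)$. Then $\gh_\C=\bigoplus\gh_i$, each $\gh_i$ is spanned
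by the values of $\cK_0(\gh_i)$, and $\gh_i=0$ if $\dim U_i\leq4$.
\end{lemma}

\begin{proof}
Let $R\in\cK_0(\gh_\C)$. Pair symmetry gives $R(U_i,U_j)=0$ for $i\ne j$. The
first Bianchi identity then gives $R(U_i,U_i)U_j=0$. So $R=\sum R_i$ with
$R_i\in\cK_0(\gh_i)$, and the first two assertions follow from Theorem
\ref{criterion}.

If $\dim U_i\leq4$ then $U_i\ne V_\C$. We may therefore choose $\cO$ so that each
$X\in\cO$ has a non--null component $X_i$ in $U_i$. If $R(X,\cdot)=0$, then $R_i$
is a Ricci--flat curvature tensor on the orthogonal complement of $X_i$ in $U_i$.
That space has dimension at most $3$, so $R_i=0$.
\end{proof}

For euclidean representations we use the following result of Berger, Simons and
Alekseevskii \cite{B1955, S1962, Ale1968}; see also \cite[Chapter 10]{Bes1987}.

\begin{proposition}\label{compact}
Let $\gh_u\subset\so(V_u)$ be irreducible, with $V_u$ euclidean and
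$\cK_0(\gh_u)\ne0$. Then $\gh_u$ is one of
$$
\so(k),\ \ \gu(m),\ \ \su(m),\ \ \gsp(m)+\gsp(1),\ \ \gsp(m)+\gu(1),\ \ \gsp(m),\ \ \gg_2,\ \ \spin(7)
$$
in its standard representation. The values of $\cK_0(\gu(m))$ lie in $\su(m)$.
For $m\geq2$ the values of $\cK_0(\gsp(m)+\gsp(1))$ lie in $\gsp(m)$.
\end{proposition}

We now prove the necessity in Theorem \ref{main}. Let $\gh$ be completely
reducible, and choose the $U_i$ of Lemma \ref{split} to be minimal nondegenerate
invariant subspaces. Each is either irreducible, or of the form $U\oplus U^*$
with $U$ irreducible and isotropic. By Schur's lemma, $\gh_i$ is semisimple in
the first case. In the second case it is semisimple or the sum of a semisimple
algebra and the scalars on $U$.

Thus $\gh_i$ is the Lie algebra of a reductive algebraic subgroup of $SO(U_i)$.
It has a compact real form $\gh_u$ that preserves a euclidean real form $V_u$ of
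$U_i$. The representation on $V_u$ is irreducible, because $U_i$ is minimal. The
equations defining $\cK_0$ are linear, so $\cK_0(\gh_i)=\cK_0(\gh_u)\otimes\C$.
If $\gh_i\ne0$, Lemma \ref{split} and Proposition \ref{compact} show that
$(\gh_u,V_u)$ is in the first column of (\ref{table}).

The nonzero $\gh_i$ are now the simple ideals of $\gh_\C$, and $U_i=\gh_iV_\C$.
So complex conjugation permutes these pairs $(\gh_i,U_i)$. Two pairs that are
exchanged give the complex member of a family. A pair that is preserved gives a
real member. We run through the real members.

{\bf Case (1):} The algebra is the full orthogonal algebra of a real form of
$U_i$.

{\bf Case (2):} The centralizer of $\gh_i$ in $\so(U_i)$ has dimension $1$. Its
real form has a generator $J$ with $J^2=-1$ or $J^2=1$. This gives $\su(r,s)$ or
$\gsl(m;\R)$.

{\bf Case (3):} The centralizer is $\gsl(2;\C)$. Its real form is $\gsp(1)$ or
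$\gsl(2;\R)$. This gives $\gsp(r,s)$ or $\gsp(m;\R)$.

{\bf Cases (4) and (5):} The algebra $\gg_{2,\C}$ has two real forms. The spin
representation of a real form of $\so(7;\C)$ is real exactly for $\so(7)$ and
$\so(3,4)$. In each case the invariant form is unique up to a real factor.

This proves the necessity, and shows that (\ref{table}) lists all members of the
five families.

\section{Real Form Families of Einstein Cones}\label{sec4}

Let $L_u=G_u/K_u$ be a compact homogeneous Einstein manifold with metric $g$,
scaled so that the cone $dt^2+t^2g$ is Ricci--flat. Let $\sigma$ be an involution
of $G_u$ that preserves $K_u$ and $g$, with eigenspaces $\gm^\pm$ on the tangent
space. As in \cite{CW2018}, $\sigma$ defines a real form $L_\sigma$ of
$L_\C=G_\C/K_\C$ with tangent space $\gm^++\sqrt{-1}\,\gm^-$. The holomorphic
extension of $g$ restricts to an Einstein metric on $L_\sigma$ of signature
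$(\dim\gm^+,\dim\gm^-)$.

The cones over $L_u$, $L_\sigma$ and $L_\C$ are analytic. Their holonomy algebras
are therefore spanned by the values of the curvature and its covariant
derivatives at one point, and these tensors have a common complexification. Let
$\gh_u$ be the holonomy algebra of the cone over $L_u$. Then the cone over
$L_\sigma$ is Ricci--flat, and its holonomy algebra is a real member of the family
of $\gh_u$. The real part of the holomorphic cone $\C^*\times L_\C$ is Ricci--flat,
and its holonomy algebra is the complex member.

\begin{lemma}\label{cones}
Every entry of {\rm(\ref{table})} is the holonomy algebra of a Ricci--flat cone
of this kind, after possibly reversing the sign of the metric. For a real member,
$\langle T,T\rangle$ may be given any sign that occurs in the representation
space.
\end{lemma}

\begin{proof}
Since we may reverse the metric, it suffices to obtain each real member that has
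a positive direction from a cone with $\langle T,T\rangle>0$.

We use the following facts \cite{Ga1979, Ba1993, BFGK1991, BG2008}. The cone over
a compact simply connected Einstein manifold other than a round sphere is
irreducible. It has holonomy contained in $SU(m)$, $Sp(m)$, $G_2$ or $Spin(7)$
exactly when the base is, respectively, Sasaki--Einstein, $3$--Sasakian, strictly
nearly K\"ahler of dimension $6$, or nearly parallel $G_2$. In all these cases the
base has a real Killing spinor, and so is locally irreducible.

{\bf Case (1):} $L_u=S^2\times S^{k-3}$. This is reducible, so $\gh_u=\so(k)$.
Its real forms include products of pseudo--spheres of every signature. They give
all $\so(a,b)$ with $a\geq1$.

{\bf Case (2):} $L_u=SO(m+1)/SO(m-1)$, the Sasaki--Einstein circle bundle over
the complex quadric of dimension $m-1$. The quadric has no complex contact
structure, so $L_u$ is not $3$--Sasakian and $\gh_u=\su(m)$. The tangent space is
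$\so(2)\oplus(\R^2\otimes\R^{m-1})$, and the first summand is the Reeb direction.
The involution $\Ad\,\diag(1,1,I_{r-1},-I_s)$ fixes that direction and gives
$\su(r,s)$, $r\geq1$. The involution $\Ad\,\diag(1,-1,I_{m-1})$ reverses it and
gives $\gsl(m;\R)$.

{\bf Case (3):} $L_u=SU(m+1)/S(U(1)\times U(m-1))$, where $U(1)$ acts by scalars
on $\C^2$, with its $3$--Sasakian metric. Then $\gh_u=\gsp(m)$. The tangent space
is $\su(2)\oplus(\C^2\otimes\C^{m-1})$. The two kinds of involution in Case (2)
now give $\gsp(r,s)$, $r\geq1$, and $\gsp(m;\R)$.

{\bf Case (4):} $L_u=SO(5)/U(2)$ with its nearly K\"ahler metric, so
$\gh_u=\gg_2$. The real forms $SO(1,4)/U(2)$ and $SO(3,2)/GL(2;\R)$ have signatures
$(2,4)$ and $(3,3)$. Their cones give $\gg_{2(2)}$ in signatures $(3,4)$ and
$(4,3)$.

{\bf Case (5):} $L_u=[Sp(2)\times Sp(1)]/[Sp(1)\times Sp(1)]$, the squashed
$7$--sphere, whose cone has $\gh_u=\spin(7)$. Replacing $Sp(2)$ by $Sp(1,1)$ gives
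signature $(3,4)$. The cone has signature $(4,4)$ and holonomy $\spin(3,4)$.
\end{proof}

The spaces in Cases (4) and (5) belong to the weakly symmetric families (11) and
(18) of \cite{CW2018}.

\begin{proposition}\label{products}
An algebra as in Theorem {\rm\ref{main}} is a conformal holonomy algebra, except
possibly when $V_0=0$, $\ell=1$ and $\gh_1$ is a real member.
\end{proposition}

\begin{proof}
Split $V_0$ into nondegenerate lines, and assign to each line the cone $\R^+$
with metric $\pm dt^2$. To each $(\gh_i,V_i)$ assign a cone from Lemma
\ref{cones}. The product is a Ricci--flat cone with $T=\sum T_j$ and holonomy
algebra $\gh$.

We can choose the radii $t_j\ne0$ so that $\sum\langle T_j,T_j\rangle=0$. Indeed, a
complex factor contributes ${\rm Re}\,t_j^2$, which takes every real value. If
there is no complex factor then there are at least two real factors. Since $V$ is
indefinite, Lemma \ref{cones} lets us give two of them opposite signs.

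Let $\cN$ be the component of the null hypersurface that contains the product of
the bases $L_j$ at these radii. By fact (b), the conformal holonomy algebra of
$\cN/\R^+$ is contained in $\gh$. The curvature of each factor vanishes in the
radial directions, so loops in $L_j$ generate the whole holonomy algebra of that
factor. These loops lie in $\cN$. Hence equality holds.
\end{proof}

\section{A Single Real Summand}\label{sec5}

It remains to realize the indefinite real members $\gh'\subset\so(V)$ of
(\ref{table}). Let $H'\subset SO(V)$ be the connected group with Lie algebra
$\gh'$. The flat conformal structure lives on the space of null rays in $V$, and
its tractor bundle is the trivial bundle with fiber $V$.

For families (1), (2), (4) and (5), the group $H'$ has an open orbit $Q$ in that
space, with an equivariant fibration $\pi:Q\to\cF$ over a real flag manifold of
$H'$. For families (1), (4) and (5), $\cF$ is the real projective quadric. For
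$\su(r,s)$ it is the CR hyperquadric. For $\gsl(m;\R)$ it is the manifold of
incident points and hyperplanes. Always $\dim\cF\geq3$.

\begin{lemma}\label{bumps}
Let $D$ be a closed ball in a big cell of $\cF$. Suppose that $Q$ has a non--flat
conformal structure with a parallel $H'$--structure on its tractor bundle, and
that both agree with the standard ones outside $\pi^{-1}(D)$. Then $\gh'$ is a
conformal holonomy algebra.
\end{lemma}

\begin{proof}
Transport a nonzero value of the curvature to a point just outside
$\pi^{-1}(D)$. In the standard trivialization it is an element $0\ne Z\in\gh'$.

Choose disjoint closed balls $D_1,\dots,D_d$ in $\cF$, where $d=\dim\gh'$. A
one--parameter subgroup of $H'$ contracts the big cell to a point. So the set of
$h\in H'$ that map $D$ into the interior of $D_i$ is open and nonempty. Since
$\gh'$ is simple, the elements $\Ad(h)Z$ with $h$ in any nonempty open set span
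$\gh'$. We can therefore choose $h_i$ with $h_iD\subset D_i$ so that the
$\Ad(h_i)Z$ form a basis of $\gh'$.

Transplant the given structure by $h_i$ over each $D_i$, and keep the standard
structure on the connected complement. The result has a parallel $H'$--structure,
and its holonomy algebra contains every $\Ad(h_i)Z$.
\end{proof}

{\bf Case (1):} Perturb a conformally flat metric inside a ball so that it is no
longer conformally flat, and apply Lemma \ref{bumps}.

{\bf Case (2):} Put $N=m-1\geq2$. Let $\{\varphi=0\}\subset\C^N$ be a Levi
nondegenerate real hypersurface. The K\"ahler metric with potential
$|z_0|^2\varphi$ on $\C^*\times\C^N$ is a cone near $\varphi=0$. Its determinant
is $\pm|z_0|^{2N}J(\varphi)$, where $J$ is Fefferman's Monge--Amp\`ere operator.

Fefferman's iteration \cite{F1976} changes the defining function, by a local
formula, so that $|J(\varphi)|=1+O(\varphi^3)$. Then $\Ric=0$ along $\varphi=0$,
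and $z_0^Ndz_0\wedge dz_1\wedge\dots\wedge dz_N$ is parallel along that
hypersurface. By fact (b), the resulting conformal structure has a parallel
$SU(r,s)$--structure. It is flat only if the hypersurface is spherical
\cite{CG2008}. A small non--spherical perturbation of the hyperquadric, supported
in a ball, now satisfies the hypothesis of Lemma \ref{bumps}.

For $\gsl(m;\R)$, replace $z_j$ and $\bar z_j$ by independent real variables. The
iteration and the curvature formulas are algebraic identities in finite jets of
$\varphi$, so they hold in this real form too. The tractor curvature is an
algebraic function of a finite jet. It is not identically zero in the first real
form, hence not in the second. So jets arbitrarily near the flat one have nonzero
curvature. Realize such a jet by a perturbation supported in a ball, and apply
Lemma \ref{bumps}.

{\bf Cases (4) and (5):} Generic $2$--plane fields in dimension $5$ and generic
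$3$--plane fields in dimension $6$ determine conformal structures by local
formulas \cite{N2005, Br2006}. Their tractor connections are induced from the
normal Cartan connections of the plane fields, with groups $G_{2(2)}$ and
$Spin(3,4)$ respectively \cite{HS2011}. Genericity is an open condition, and
flatness is a nontrivial condition on finite jets. So a small perturbation of the
standard plane field inside a ball satisfies the hypothesis of Lemma \ref{bumps}.

{\bf Case (3):} Here we use a local hyperk\"ahler quotient \cite{HKLR1987}. Let
$\A$ be the commutant of $\gh'$, which is the algebra of quaternions or of split
quaternions. Let $I_0=1,I_1,I_2,I_3$ be its standard basis, with
$\langle I_av,I_av\rangle=\epsilon_a\langle v,v\rangle$. Put
$$
u\wedge_\A v={\sum}_a\epsilon_a\,I_au\wedge I_av .
$$
Up to a factor, this is the projection of $u\wedge v$ to $\gh'$.

We have $V_\C=E\otimes\C^2$ with $E$ symplectic of dimension $2m$, and
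$\gh'_\C=S^2E$. A generic null vector $X$ has rank two. It determines an
isotropic plane $\Pi_X\subset E$, with $(\A X)_\C=\Pi_X\otimes\C^2$. The elements
$u\wedge_\A v$ with $u,v\perp\A X$ span a real form of $S^2(\Pi_X^\perp)$. A
generic element $A_0$ of this real form has kernel exactly $\A X$.

Fix such $X$ and $A_0$. Choose $Y\in V$ with $\langle Y,X\rangle=1$ and
$\langle I_aY,X\rangle=0$ for $a>0$. On $V\oplus\A e$, where $e$ is a unit vector,
put $A=A_0+Y\wedge_\A e$. Then $A$ is skew, commutes with $\A$, and $AX=e$. So the
set
$$
S=\{x : \langle I_aAx,x\rangle=0,\ a=1,2,3\}
$$
is a submanifold near the ray through $X$. Form its local quotient by the flow of
$A$.

The tangent space of the quotient at $x$ is $P_x=(\A Ax)^\perp$. Its Levi--Civita
connection is obtained by projecting the flat derivative to $P_x$ along
horizontal curves. Hence the $I_a$ are parallel, and the quotient is Ricci--flat.
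The position vector $x$ lies in $P_x$, and defines a field $T$ with
$\nabla T={\rm id}$. At $X$ we have $P_X=V$ and $\langle T,T\rangle=0$. Thus we get
a conformal manifold of dimension $4m-2\geq6$, with holonomy algebra
$\gh\subset\gh'$.

Let $A_x$ be the compression of $A$ to $P_x$. It annihilates $\A x$, and at $X$ it
equals $A_0$. So for $x$ near $X$ its image is exactly $(\A x)^\perp\cap P_x$.
Apply the Gauss equation to the bundle $P$ over $S$, with orthogonal normal frame
$I_aAx$. The projected connection has curvature
$\pm\langle Ax,Ax\rangle^{-1}A_xu\wedge_\A A_xv$. It differs from the pullback of
the connection on the quotient by $\vartheta\otimes A_x$, where $\vartheta$ is the
connection form of the flow. Therefore
$$
R(u,v)\equiv\pm\langle Ax,Ax\rangle^{-1}\,A_xu\wedge_\A A_xv \pmod{\R A_x}.
$$
By Lemma \ref{divergence} and (\ref{open}), it follows that
$\gh_\C\cap S^2(\Pi_{X'}^\perp)$ has codimension at most $1$ in
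$S^2(\Pi_{X'}^\perp)$, for all $X'$ in an open set of null vectors.

Suppose that two independent quadratic forms $q_1,q_2\in(S^2E)^*$ annihilate
$\gh_\C$. Their restrictions to $\Pi^\perp$ are linearly dependent for a Zariski
dense set of isotropic planes $\Pi$, hence for all. Two symplectically orthogonal
vectors $v,w$ lie in some $\Pi\subset\Pi^\perp$, so $q_1(v)q_2(w)=q_2(v)q_1(w)$.
Two generic vectors of $E$ are both orthogonal to some $w$ with $q_2(w)\ne0$. So
$q_1/q_2$ is constant, a contradiction.

Thus $\gh_\C$ has codimension at most $1$ in $\gsp(m;\C)$. A complex simple Lie
algebra of rank at least $2$ has no subalgebra of codimension $1$. Hence
$\gh=\gh'$.

\medskip
Together with Proposition \ref{products}, this completes the proof of Theorem
\ref{main}. Corollary \ref{irred} follows by taking the irreducible indefinite
entries of (\ref{table}).

\section{Isotropy Representations and Special Signatures}\label{sec6}

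We first return to the question of Alt, Di Scala and Leistner.

\begin{corollary}\label{isotropy}
{\rm(i)} The only irreducible isotropy algebras of semisimple pseudo--riemannian
symmetric spaces that occur as conformal holonomy algebras are $\so(p+1,q+1)$ and
$\so(k;\C)$ with $k\geq5$.

{\rm(ii)} Let $\gh'$ be a member of the real form family of the isotropy algebra
of a compact simply connected irreducible symmetric space other than $S^k$,
$\C P^m$ and $\H P^m$. Then every conformal manifold with $\gh\subset\gh'$ is
conformally flat.
\end{corollary}

\begin{proof}
Both algebras in (i) are isotropy algebras of real or complex pseudo--spheres.
For the other algebras in Corollary \ref{irred}, every curvature tensor with
values in the algebra is Ricci--flat \cite[Chapter 10]{Bes1987}. A semisimple
symmetric space has nondegenerate Ricci tensor. This gives (i).

In (ii), the compact member is irreducible and is not listed in Proposition
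\ref{compact}, so it has $\cK_0=0$. Complexification gives $\cK_0(\gh')=0$. Then
$\gh=0$ by Theorem \ref{criterion}.
\end{proof}

In particular, a holonomy reduction to $PSU(2,1)\subset SO(4,4)$ or to
$PSp(2,1)\subset SO(6,8)$, the cases studied in \cite{ADL2014}, forces conformal
flatness. The same holds for the group $Spin(1,8)\subset SO(8,8)$ of
\cite{Alt2012}.

Finally we sort the entries of (\ref{table}) by their number of negative
directions. The ranges of $k$ and $m$ are as in that table.
\begin{equation}\label{low}
\begin{tabular}{|c|l|}\hline
negative directions & summands\\ \hline\hline
$0$ & $\so(k)$, \ $\su(m)$, \ $\gsp(m)$, \ $\gg_2$, \ $\spin(7)$\\ \hline
$1$ & $\so(k-1,1)$\\ \hline
$2$ & $\so(k-2,2)$, \ $\su(m-1,1)$\\ \hline
$3$ & $\so(k-3,3)$, \ $\gsl(3;\R)$, \ $\gg_{2(2)}$\\ \hline
\end{tabular}
\end{equation}
For conformal signature $(n-q,q)$ with $q\leq2$, the completely reducible
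holonomy algebras are exactly the direct sums of entries of (\ref{low}) and a
trivial representation, with total signature $(n-q+1,q+1)$. The irreducible ones
are as follows.
\begin{equation}
\begin{tabular}{|l|l|}\hline
conformal signature & irreducible holonomy algebras\\ \hline\hline
riemannian $(n,0)$ & $\so(n+1,1)$\\ \hline
lorentzian $(n-1,1)$ & $\so(n,2)$; \ $\su(n/2,1)$ for even $n$\\ \hline
trans--lorentzian $(n-2,2)$ & $\so(n-1,3)$; \ $\gg_{2(2)}$ for $n=5$\\ \hline
\end{tabular}
\end{equation}
The first two rows recover the results of \cite{A2007, DL2011, ADL2014}.

\end{document}
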